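\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\GR}{GR}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LM}{\mathcal{L}}

\begin{document}

\title{Topological entropy and iterated Burau matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Fried and Kolev bounded the entropy of a braid from below by means of
  its Burau matrix. Iterating Fox's derivatives gives a sequence of such
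  bounds. We show that they converge to the entropy of every braid, with
  an error $O(1/m)$ at the $m$-th step, and that the second one is already
  positive for every pure braid of positive entropy. The
  Andersen--Masbaum--Ueno conjecture for surfaces of genus zero follows.
\end{abstract}

\maketitle

\section{Introduction}

An orientation-preserving homeomorphism $f$ of the disk which permutes $n$
interior points determines, up to full twists, a braid
$\alpha\in B_n\subset\Aut(F_n)$. Write $\GR(\alpha)$ for the exponential
growth rate of word length in the free group $F_n$ under iteration of
$\alpha$. The topological entropy of $f$ is at least
$\ln\GR(\alpha)$, and no better bound holds in the isotopy
class~\cite{Bow,FLP}. If $B_\alpha$ is the Burau matrix and $R$ denotes the
spectral radius, the theorem of Kolev~\cite{Kol}, implicit in
Fried~\cite{Fri}, states that
\begin{equation}\label{Kolev}
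  \GR(\alpha)\geq\sup_{\abs{t}=1}R\bigl(B_\alpha(t)\bigr).
\end{equation}

This estimate has two defects. First, it is not sharp. For a pseudo-Anosov
braid, Band and Boyland~\cite{BB} proved that equality holds at a root of
unity exactly when the invariant foliations have an odd number of prongs
at each puncture and an even number at each interior singularity. If there
is an odd interior singularity, McMullen~\cite{McM13} showed that a gap
remains even when the homology of all finite covers is used.
Koberda~\cite{Kob} extended the inequality to the
Lawrence--Krammer--Bigelow representation, without obtaining equality.
There are exact formulas, such as Kawashima's~\cite{Kaw}, but they involve
matrices over non-commutative group rings.

Second, \eqref{Kolev} may give nothing, since the Burau representation has
a kernel for $n\geq5$~\cite{Big99}. Hadari~\cite{Had} and Liu~\cite{Liu}
proved that positive entropy is visible in the homology of some finite
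cover, but their cover depends on the braid.

We remove both defects by adding strands instead of passing to covers. The
Fox derivatives of a braid on $n$ strands are combinations of braids on
$n+1$ strands, so they can be differentiated again. After $m$ steps we
abelianize, and obtain a matrix $B^{(m)}_\alpha(t)$ of size
$n(n+1)\dotsm(n+m-1)$, whose entries are Laurent polynomials in variables
$t=(t_{ij})$; see Section~\ref{Matrices}. Put
\begin{equation*}
  R_m(\alpha)=\sup_{\abs{t_{ij}}=1}R\bigl(B^{(m)}_\alpha(t)\bigr).
\end{equation*}
The Burau matrix is the case $m=1$ with all variables equal.

\begin{thm}\label{Main}
  For each $n\geq2$ there is a constant $C$ such that, for all
  $\alpha\in B_n$,
  \begin{align}
    R_m(\alpha) & \leq\GR(\alpha)^{m}   &  & \text{for all }m\geq1,\label{Upper}             \\
    R_m(\alpha) & \geq\GR(\alpha)^{m-C} &  & \text{for all }m\geq\GR(\alpha)^{C}.\label{Lower}
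  \end{align}
  In particular,
  \begin{equation*}
    \GR(\alpha)=\sup_{m\geq1}R_m(\alpha)^{1/m}=\lim_{m\to\infty}R_m(\alpha)^{1/m}.
  \end{equation*}
  For~\eqref{Lower} it is enough to use values $t_{ij}=\pm1$ for which
  $\alpha\mapsto B^{(m)}_\alpha(t)$ is an integral representation of $B_n$.
\end{thm}

To decide whether the entropy is positive, we may replace the braid by a
pure power. Two steps are then enough.

\begin{thm}\label{Second}
  If $\alpha$ is a pure pseudo-Anosov braid, then its Gassner matrix or its
  Lawrence--Krammer--Bigelow matrix has an eigenvalue of modulus greater
  than $1$ for some parameters of modulus $1$. For any pure braid $\alpha$,
  \begin{equation*}
    \GR(\alpha)>1\iff R_2(\alpha)>1.
  \end{equation*}
\end{thm}

Let $\rho_{r,c}$ be the projective $\mathrm{SO}(3)$ quantum representation
of a mapping class group, at odd level $r$ and with boundary colors $c$.
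Andersen, Masbaum and Ueno~\cite{AMU} conjectured that these
representations detect pseudo-Anosov pieces; we follow the formulation
in~\cite[Conjecture~1]{Det}. In genus zero this was known for four boundary
components~\cite{AMU} and for special families of mapping
classes~\cite{EJ,San,Det}.

\begin{cor}\label{AMUzero}
  Let $g$ be a mapping class of a compact surface of genus zero, fixing the
  boundary and having a pseudo-Anosov piece. There is a coloring $c$ such
  that $\rho_{r,c}(g)$ has infinite order for all large odd $r$.
\end{cor}

\begin{rem}
  The matrices $B^{(m)}_\alpha$ are not new. They come from the Long--Moody
  construction~\cite{Lon}, iterated as in~\cite{CS}, and are multivariable
  relatives of Lawrence's representations~\cite{Law}.
  Inequality~\eqref{Upper} is a variant of those in~\cite{Fri,Kob}, and the
  use of traces to enumerate extensions of a braid is due to Jiang and
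  Zheng~\cite{JZ}. The new statements are~\eqref{Lower},
  Theorem~\ref{Second} and its corollary. The idea behind~\eqref{Lower} is
  that the Burau estimate would be sharp if the strands were placed at the
  odd singularities. A trace sums over all ways of placing new strands at
  fixed points, and a high symmetric power of the Burau representation
  makes the right placement dominate.
\end{rem}

\section{The braid group and the iterated Burau matrices}\label{Matrices}

\subsection{Iterated free derivatives}

As in~\cite{Bir,Kol}, $B_n$ acts on the right on
$F_n=\langle x_1,\dots,x_n\rangle$: the generator $\sigma_i$ sends $x_i$ to
$x_ix_{i+1}x_i^{-1}$ and $x_{i+1}$ to $x_i$, and fixes the other $x_j$. The
pure braid group $P_n$ is generated by
\begin{equation*}
  A_{ij}=\sigma_{j-1}\dotsm\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\dotsm\sigma_{j-1}^{-1},
  \qquad i<j.
\end{equation*}
We embed $B_n$ in $B_{n+1}$ as usual, and $F_n$ in $B_{n+1}$ by
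$x_i=A_{i,n+1}$. Then $\alpha^{-1}w\alpha=(w)\alpha$ for $w\in F_n$, and
$P_{n+1}=P_n\ltimes F_n$. By the chain rule for Fox derivatives,
\begin{equation*}
  J(\alpha)=\Bigl(\alpha\,\frac{\partial\,(x_i)\alpha}{\partial x_j}\Bigr)_{1\leq i,j\leq n}
\end{equation*}
extends to a ring morphism from $\Z B_n$ to the $n\times n$ matrices over
$\Z B_{n+1}$. Applying $J$ to each entry, and repeating, we get a matrix
$J^m(\alpha)$ over $\Z B_{n+m}$.

The entries of $J^m(\alpha)$ involve only the group
$\langle\alpha\rangle\ltimes F_n\ltimes\dots\ltimes F_{n+m-1}$, generated
by $\alpha$ and the $A_{ij}$ with $n<j\leq n+m$. For these pairs $(i,j)$
take variables $t_{ij}$, with the convention that $t_{ij}=t_{i'j}$ whenever
$i,i'\leq n$ lie in the same cycle of the permutation of $\alpha$. There is
a character $\chi_t$ of this group with $\chi_t(\alpha)=1$ and
$\chi_t(A_{ij})=t_{ij}$. We define
\begin{equation*}
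  B^{(m)}_\alpha(t)=\chi_t\bigl(J^m(\alpha)\bigr).
\end{equation*}
We have $B^{(m)}_{\alpha^p}(t)=B^{(m)}_\alpha(t)^p$. If
$t_{1j}=\dots=t_{nj}$ for all $j$, we obtain a representation of $B_n$. For
a pure braid the variables are independent, and $B^{(1)}_\alpha$ is the
\emph{Gassner matrix}.

\subsection{Adding and deleting strands}

If $\rho$ is a finite-dimensional complex representation of $P_{n+1}$, then
$\LM\rho=\rho\circ J$ is a representation of $P_n$, of dimension
$n\dim\rho$. Extend $\chi_t$ to $P_{n+m}$, trivially on $P_n$. Then
$B^{(m)}_\alpha(t)=(\LM^m\chi_t)(\alpha)$ for $\alpha\in P_n$.

\begin{lem}\label{Functor}
  \begin{enumerate}
    \item[(a)] $\LM$ sends subquotients of $\rho$ to subquotients of $\LM\rho$.
    \item[(b)] Let $V$ be a representation of $P_n$, pulled back to
          $P_{n+1}$ by deleting the last strand. Then
          $\LM(\rho\otimes V)\simeq\LM\rho\otimes V$ and
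          $\LM V\simeq V^{\oplus n}$.
    \item[(c)] Suppose that $\rho$ is pulled back from $\rho'$ by deleting
          a strand $i\leq n$. Then $\LM\rho$ is block triangular with two
          diagonal blocks. One is the pull-back of $\LM\rho'$, and the other
          takes its values in $\rho(P_{n+1})$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Parts (a) and (b) follow from the definition, since a pure braid acts
  trivially on $H_1(F_n)$. For (c), write $(x_i)\beta=wx_iw^{-1}$. Its
  derivative with respect to $x_j$ is
  $(1-wx_iw^{-1})\,\partial w/\partial x_j+\delta_{ij}w$, which becomes
  $\delta_{ij}w$ when $x_i=1$. The other rows and columns give the Jacobian
  of the smaller braid, because $\partial/\partial x_j$ commutes with the
  substitution $x_i=1$ for $j\neq i$.
\end{proof}

Thus, if $\alpha'$ is obtained from a pure braid $\alpha$ by deleting
strands, we find by setting some variables equal to $1$ that
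\begin{equation}\label{Monotone}
  R_m(\alpha')\leq R_m(\alpha)\leq R_{m+1}(\alpha).
\end{equation}
Also $B^{(m)}_\alpha(1)$ has finite order for every braid, so that
$R_m\geq1$.

\subsection{The Lawrence--Krammer--Bigelow matrix}

We write $K_\alpha(q,u)$ for the matrix defined in~\cite[\S3]{Kra}, where
$u$ is called $t$.

\begin{lem}\label{LKB}
  If $\alpha\in P_n$ and $\abs{q}=\abs{u}=1$, then
  $R(K_\alpha(q,u))\leq R_2(\alpha)$.
\end{lem}

\begin{proof}
  The kernel of $(v_i)\mapsto\sum v_i\,\rho(x_i-1)$ is a subrepresentation
  of $\LM\rho$, namely $H_1(F_n;\rho)$. Hence $\LM^2\chi_t$ contains
  \begin{equation*}
    H_1\bigl(F_n;H_1(F_{n+1};\chi_t)\bigr)=H_2(F_n\ltimes F_{n+1};\chi_t),
  \end{equation*}
  the twisted homology of the space of ordered pairs of distinct points in
  the punctured disk. Take $t_{ij}=q$ for $i\leq n$, and
  $t_{n+1,n+2}=u^2$. By transfer, this contains the twisted homology of the
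  space of unordered pairs, which for generic $(q,u)$ is Krammer's
  representation~\cite[Theorem~4.1]{Big01}. The inequality extends to all
  $(q,u)$ by continuity.
\end{proof}

\section{Growth rate and fixed points}

\subsection{Standard representatives}

Let $D_n$ be the compact disk with $n\geq2$ holes. By Thurston's
classification~\cite{FLP,JG}, a pure braid $\beta$ has a \emph{standard
representative} $f\colon D_n\to D_n$, equal to the identity on the outer
circle, of the following form. A collar of the outer circle and annuli
around the canonical reducing curves are invariant. On each remaining
piece, $f$ is the identity or is pseudo-Anosov. In the second case,
collapsing the boundary circles of the piece gives a pseudo-Anosov map of a
sphere with marked points, of which $f$ is the blow-up.

The number $\GR(\beta)$ is the largest stretch factor of a piece, or $1$ if
no piece is pseudo-Anosov. If $\GR(\beta)>1$, take a piece which realizes
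it, keep one strand inside each of its inner boundary circles, and delete
the others. The result is a pseudo-Anosov braid with the same growth rate.
We call it a \emph{dominant subbraid} of $\beta$.

\subsection{The trace formula}

Let $\Lambda_n$ be the free abelian group on the conjugacy classes
$[\beta]$ of $P_n$, and let $\norm{\cdot}$ be the sum of the absolute
values of the coefficients. Taking the trace of $J(\beta)$ defines a linear
map $T\colon\Lambda_n\to\Lambda_{n+1}$, and
\begin{equation}\label{Character}
  \tr(\LM\rho)(\beta)=\tr\rho\bigl(T[\beta]\bigr).
\end{equation}
The computation of the Reidemeister trace by Fox
calculus~\cite{FH,Jia} (see also~\cite{JZ}) reads
\begin{equation}\label{Trace}
  T[\beta]=[\beta]-\sum_F\ind(f,F)\,[\beta_F].
\end{equation}
Here $F$ runs over the Nielsen classes of fixed points of $f$, and
$\beta_F\in\beta F_n$ is the braid obtained by adding a strand along the
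closed orbit of a point of $F$. Since the index is additive, we may also
split a class into finitely many disjoint compact sets.

\begin{lem}\label{Terms}
  Every class occurring in $T[\beta]$ has growth rate $\GR(\beta)$, and
  $\norm{T[\beta]}\leq14n\GR(\beta)$.
\end{lem}

\begin{proof}
  Take $f$ standard. A strand added at a fixed point interior to a
  pseudo-Anosov piece punctures that piece and does not change its stretch
  factor. Any other added strand punctures an identity piece, an annulus,
  or a collar attached to a boundary circle. This creates no pseudo-Anosov
  piece. The first assertion follows.

  Put $\lambda=\GR(\beta)$. The sum $\sum\abs{\ind(f,F)}$ over Nielsen
  classes depends only on the homotopy type of $f$. By~\cite{BH}, this
  homotopy type contains a relative train track map of a graph, whose
  transition matrix $M$ has spectral radius at most $\lambda$. With edge
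  lengths $\sum_{l\geq0}(\lambda+1)^{-l}M^l\mathbf{1}$, the map is
  $(\lambda+1)$-Lipschitz. Forget the vertices of valence two. At most
  $2n-2$ vertices and $3n-3$ edges remain. Slide the images of the vertices
  to vertices, and tighten. The image of an edge now runs over that edge at
  most $\lambda+3$ times. Computing the Reidemeister trace on cellular
  chains gives
  \begin{equation*}
    \norm{T[\beta]}\leq1+(2n-2)+(3n-3)(\lambda+3)\leq14n\lambda.\qedhere
  \end{equation*}
\end{proof}

\section{Proof of the main theorem}

\subsection{The upper bound}

Suppose that $R(\rho(\gamma))\leq\GR(\gamma)^a$ for all
$\gamma\in P_{n+1}$. By~\eqref{Character} and Lemma~\ref{Terms},
\begin{equation*}
  \abs{\tr(\LM\rho)(\beta^p)}\leq14n\,(\dim\rho)\GR(\beta)^{(a+1)p}.
\end{equation*}
Since $R(M)=\limsup\abs{\tr M^p}^{1/p}$ for every matrix $M$, we get
$R((\LM\rho)(\beta))\leq\GR(\beta)^{a+1}$. Starting from $\chi_t$ and
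$a=0$, induction proves~\eqref{Upper} for pure braids. The general case
follows by taking a power.

\subsection{Finding the odd singularities}

We need the following known fact (compare~\cite{BB}).

\begin{lem}\label{Orient}
  Let $\phi$ be a pseudo-Anosov map of a marked sphere, with stretch factor
  $\lambda$. Lift it to the double cover $X$ branched over a set $Z$ of
  fixed points. If $Z$ is the set of all points with an odd number of
  prongs, then one of $\pm\lambda$ is a simple eigenvalue on $H_1(X)$, and
  the others have smaller modulus. Otherwise all eigenvalues have modulus
  less than $\lambda$.
\end{lem}

\begin{proof}
  In the first case the lifted foliations are orientable, and the assertion
  is~\cite[Theorem~5.3]{McM03}. The leading eigenvector in cohomology is
  the class of a closed $1$-form defining one of the foliations. In the
  second case we may assume $Z\neq\emptyset$. The orientation character of
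  the foliations is non-trivial, since one-pronged points exist, and it
  differs from the character defining $X$. So the foliations of $X$ are not
  orientable. Apply the same theorem to their orientation cover. There
  $H^1(X)$ is the invariant part of the cohomology, whereas the leading
  eigenvector is anti-invariant.
\end{proof}

In the next two lemmas, $\alpha\in P_n$ is pseudo-Anosov with stretch
factor $\lambda$. Let $\phi$ be the corresponding map of the sphere, the
outer circle being collapsed to a point $\infty$. We assume that $\phi$
fixes all singular and marked points, and all their prongs. Let $O$ be the
set of points other than $\infty$ with an odd number of prongs, and let $k$
be its cardinality. The Euler--Poincar\'e formula gives $3\leq k\leq2n-3$.

For $\gamma\in P_{n+k}$, let $V(\gamma)$ be the Burau matrix at $-1$ of the
braid formed by the last $k$ strands. This is a $k\times k$ integer matrix.

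\begin{lem}\label{Dominant}
  Write $T^k[\alpha]=\sum c_\gamma[\gamma]$ with all $c_\gamma\neq0$. Then
  $R(V(\gamma))\leq\lambda$ for every term, with equality for at least one.
  Whenever equality holds, $c_\gamma>0$, one of $\pm\lambda$ is a simple
  eigenvalue of $V(\gamma)$, and the others have smaller modulus.
\end{lem}

\begin{proof}
  Apply~\eqref{Trace} $k$ times, with a standard representative at each
  step. By the proof of Lemma~\ref{Terms}, each braid that appears has
  exactly one pseudo-Anosov piece $Y$, and collapsing the boundary circles
  of $Y$ gives back $\phi$. Each strand is cut off from $Y$ by one of these
  circles. We call the corresponding fixed point of $\phi$ its
  \emph{location}. Adding a strand does not change the earlier locations.
  In the term $[\beta]$ of~\eqref{Trace} the new strand is located at
  $\infty$. We split the Nielsen classes according to location.

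  Let $\gamma$ be one of the final braids. Consider the double cover of
  $D_{n+k}$ whose monodromy is $-1$ around the last $k$ holes and $1$ around
  the others. By Lemma~\ref{Functor}(c), the Gassner matrix of $\gamma$ at
  these signs has the eigenvalues of $V(\gamma)$, together with some
  eigenvalues $\pm1$. Therefore, off the unit circle and counting
  multiplicities, $V(\gamma)$ has the same eigenvalues as the lift of
  $\gamma$ on the first homology of this cover. Annuli and identity pieces
  contribute only roots of unity. By the Mayer--Vietoris sequence we may
  thus restrict the cover to $Y$, and then collapse the boundary circles.
  We obtain a double cover of the sphere. It is branched at a point
  $z\neq\infty$ if and only if an odd number of new strands are located at
  $z$.

  There are exactly $k$ new strands. So Lemma~\ref{Orient} shows that
  $R(V(\gamma))<\lambda$ unless one new strand is located at each point of
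  $O$. In that case $V(\gamma)$ has the asserted spectrum.

  It remains to find the coefficients of these terms. At each step the new
  strand goes to a point $z\in O$, with $r$ prongs, at which no new strand
  is yet located. If $z$ is not a puncture of $\alpha$, it is an interior
  fixed point of $Y$, of index $1-r<0$. If it is a puncture, the fixed
  points with location $z$ lie on the boundary circle of one hole. They are
  Nielsen equivalent, and their total index is $-r<0$ (see~\cite{JG}). In
  both cases the coefficient in~\eqref{Trace} is positive. Thus there are
  $k!$ such terms, all with positive coefficients. They cannot cancel with
  the other terms, on which the class function $R\circ V$ is smaller.
\end{proof}

\begin{lem}\label{Power}
  There is a number $d_0$, depending only on $n$, such that
  \begin{equation*}
    R\bigl((\LM^k\Sym^dV)(\alpha)\bigr)\geq\lambda^d\,d^{-k}
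  \end{equation*}
  for every even $d\geq\max\bigl(d_0,(2\lambda^2)^{2k^3}\bigr)$.
\end{lem}

\begin{proof}
  Let $\gamma$ occur in $T^k[\alpha]$, and let $\mu$ be an eigenvalue of
  $V(\gamma)$ with $\abs{\mu}<\lambda$. By Lemma~\ref{Dominant}, $\lambda$,
  $\mu$ and $\bar\mu$ are algebraic integers of degree at most $k$, whose
  conjugates have modulus at most $\lambda$. So $\lambda^2-\mu\bar\mu$ is a
  non-zero algebraic integer of degree at most $k^3$, whose conjugates have
  modulus at most $2\lambda^2$. Its norm is a non-zero integer, and hence
  \begin{equation*}
    1-\frac{\abs{\mu}}{\lambda}\geq\frac{\lambda^2-\mu\bar\mu}{2\lambda^2}
    \geq\delta,\qquad\text{where }\delta=(2\lambda^2)^{-k^3}.
  \end{equation*}
  Put $\epsilon_d=\sum_{i\geq d}(i+1)^ke^{-\sqrt i}$, and note that
  $(1-\delta)^i\leq e^{-\sqrt i}$ for $i\geq d\geq\delta^{-2}$.

  The trace of $\Sym^dV(\gamma)$ is the complete symmetric function $h_d$
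  of the eigenvalues. If $R(V(\gamma))<\lambda$, its modulus is at most
  $\lambda^d\epsilon_d$. Otherwise let $\nu_2,\dots,\nu_k$ be the quotients
  of the smaller eigenvalues by the leading one. As $d$ is even, the trace
  equals
  \begin{equation*}
    \lambda^d\sum_{i=0}^dh_i(\nu_2,\dots,\nu_k)
    \geq\lambda^d\Bigl(\prod_{l=2}^k\frac1{1-\nu_l}-\epsilon_d\Bigr)
    \geq\lambda^d(2^{-k}-\epsilon_d).
  \end{equation*}
  By Lemma~\ref{Terms},
  $\sum\abs{c_\gamma}\leq(42n\lambda)^k\leq(42n)^kd$. Now
  \eqref{Character} and Lemma~\ref{Dominant} give
  \begin{equation*}
    \tr(\LM^k\Sym^dV)(\alpha)\geq\lambda^d\bigl(2^{-k}-(42n)^kd\,\epsilon_d\bigr).
  \end{equation*}
  The size of this matrix is at most $(3n)^k(d+1)^{k-1}$. Since
  $d\,\epsilon_d\to0$ and $k<2n$, the lemma follows.
\end{proof}

\subsection{The lower bound}

Let $\alpha\in B_n$ be arbitrary, and put $\lambda=\GR(\alpha)$. As
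$R_m\geq1$, we may assume $\lambda>1$. There is an integer $N$, depending
only on $n$, such that $\alpha^N$ is pure and has a dominant subbraid
$\alpha'$ which fixes all singular points and prongs. Indeed, the number of
these is bounded in terms of $n$. Let $k$ and $V$ be associated with
$\alpha'$ as above. Replacing $N$ by a multiple which depends only on $n$,
we may assume $\lambda^N\geq2$. This is because only finitely many
algebraic integers of degree at most $2n$ have all their conjugates in the
disk of radius $2$.

Let $d$ be the largest even integer with $d\leq m-k$, and set
\begin{equation}\label{Signs}
  t_{ij}=
  \begin{cases}
    -1 & \text{if }n<i\leq n+k<j\leq n+k+d, \\
    1  & \text{otherwise.}
  \end{cases}
\end{equation}
These values give an integral representation of $B_n$. We compute
$\LM^m\chi_t$ by Lemma~\ref{Functor}, starting from the last strand. If
$m=k+d+1$, the first step only produces copies of the same character. That
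character is a product of $d$ factors, one for each $j$
in~\eqref{Signs}. Each factor depends only on the strand $j$ and the $k$
strands $n+1,\dots,n+k$. By (b) and (c), each of the next $d$ steps
replaces one factor by $V$, up to passing to a subquotient. We arrive at
$V^{\otimes d}$, which contains $\Sym^dV$. After the last $k$ steps,
$\LM^m\chi_t$ therefore has as a subquotient the pull-back of the
representation $\LM^k\Sym^dV$ on the strands of $\alpha'$.

Suppose $m\geq\lambda^C$. If $C$ is large enough in terms of $n$, then
$d\geq\max(d_0,\lambda^{6k^3N})$, because $\lambda\geq2^{1/N}$. Let
$p\geq1$ be the largest integer such that $\theta=\lambda^{Np}$ satisfies
$\theta^{6k^3}\leq d$. Then
\begin{equation*}
  (2\theta^2)^{2k^3}\leq d<\theta^{12k^3}.
\end{equation*}
Lemma~\ref{Power} applies to $(\alpha')^p$, whose stretch factor is
$\theta$, and gives
\begin{equation*}
  R\bigl(B^{(m)}_\alpha(t)\bigr)^{Np}\geq\theta^d\,d^{-k}\geq\theta^{d-12k^4}.
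\end{equation*}
Hence $R(B^{(m)}_\alpha(t))\geq\lambda^{m-k-1-12k^4}$. As $k<2n$, this
proves~\eqref{Lower} and Theorem~\ref{Main}. \qed

\section{Detecting positive entropy}

The second assertion of Theorem~\ref{Second} follows from the first,
applied to a dominant subbraid, together with~\eqref{Upper},
\eqref{Monotone} and Lemma~\ref{LKB}. To prove the first, we suppose that
$\alpha\in P_n$ is pseudo-Anosov, and that its Gassner matrix and
$K_\alpha$ both have spectral radius at most $1$ for all parameters of
modulus $1$. We shall construct a reducing curve.

As in~\cite{Had,Liu}, we play a Kronecker-type theorem against extremal
terms in which nothing cancels. We also use Jones's probabilistic reading
of the Burau matrix~\cite{Jon}. The reversal of strands in
Lemma~\ref{Height} resembles the inverted state sums of Park~\cite{Par}.

\subsection{Reduction to a positive braid}

Let $\Delta$ be the half twist and $B_n^+$ the monoid of positive braids.
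Our assumption is preserved by taking positive powers. It is preserved by
conjugation in $B_n$, which permutes the Gassner variables. It is also
preserved by multiplication by $\Delta^{\pm2}$, which is central and has
monomial eigenvalues in both representations.

Every pseudo-Anosov braid has a power conjugate to a rigid
braid~\cite[\S3.4]{BGG}. The exponent of $\Delta$ in the normal form of the
$p$-th power of a rigid braid is proportional to $p$. We may therefore
assume that $\alpha\in B_n^+$ and that no power of $\alpha$ lies in
$\Delta B_n^+$.

The two characteristic polynomials are monic and have Mahler measure $1$.
By Boyd's theorem~\cite{Boy}, an integer polynomial of measure $1$ is, up
to sign, a monomial times a product of cyclotomic polynomials evaluated at
monomials. So each eigenvalue is a root of unity times a monomial with
rational exponents. After one more power we may assume:
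\begin{equation}\label{Monomial}
  \text{all eigenvalues of both matrices are monomials with coefficient $1$.}
\end{equation}

Fix a positive word for $\alpha$. We draw its diagram as the graphs of $n$
functions of a time $\tau\in\mathbb{R}$, of period $1$, with no crossing at
$\tau=0$. Positions increase from left to right. At each crossing, the
strand that moves left is the \emph{upper} one. (The opposite convention
gives the mirror image, and does not affect reducibility.)

\begin{lem}\label{Pair}
  There are two strands which never cross.
\end{lem}

\begin{proof}
  For $\beta\in B_n^+$ the entries of $K_\beta(q,u)$ are polynomials in
  $u$, and Krammer proved that $K_\beta(q,0)\neq0$ if
  $\beta\notin\Delta B_n^+$~\cite[Theorem~C]{Kra}. So $K_\alpha(q,0)$ is
  not nilpotent, and by~\eqref{Monomial} some eigenvalue of $K_\alpha(q,u)$
  does not involve $u$. The basis in~\cite{Kra} is indexed by pairs of
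  positions. At $q=1$, the generator $\sigma_i$ permutes it in the natural
  way and multiplies the vector of the pair $\{i,i+1\}$ by $u$. Hence
  $K_\alpha(1,u)$ is diagonal, and its entries are the powers $u^\nu$,
  where $\nu$ is the number of crossings of a pair of strands. One of these
  numbers must be $0$.
\end{proof}

\subsection{A walk on the diagram}

From now on we use only the Gassner matrix, and write $t_a$ for the
variable of the strand $a$. A crossing with lower strand $a$ and upper
strand $c$ contributes the block
$\left(\begin{smallmatrix}1-t_a&t_c\\1&0\end{smallmatrix}\right)$.
Rescaling the coordinate of each strand $a$ by $1-t_a$ turns the Gassner
matrix into the transition matrix $M$, over one period, of the following
walk. A particle on the upper strand $c$ stays on it. A particle on the
lower strand stays with probability $t_c$, and \emph{jumps} to $c$ with
probability $1-t_c$. The entries of $M$ are polynomials, so its
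eigenvalues are monomials with non-negative exponents.

Let $W$ be a set of strands, and put $t_w=0$ for $w\in W$. A particle which
is on $w$, or to its left, can never get to its right. So $M$ becomes
block triangular. One diagonal block, $M_W$, counts the paths which stay
to the right of all strands of $W$. Each eigenvalue of $M_W$ is zero or a
monomial.

For a strand $b$, let $U_b$ be the set of strands which are always to the
right of $b$. We consider only strands with $U_b\neq\emptyset$; there is
one by Lemma~\ref{Pair}. The rest of the diagram to the right of $b$
consists of bounded portions of strands, which begin and end at crossings
with $b$. We call them \emph{$b$-arcs}.

\begin{lem}\label{Height}
  The strands of $U_b$ and the $b$-arcs carry a continuous \emph{height}
  function with the following properties. It strictly decreases with time
  along $U_b$ and strictly increases along the $b$-arcs. At each of their
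  crossings the upper strand is higher. Translation by one period lowers
  all heights by $1$.
\end{lem}

\begin{proof}
  Let $\ell$ be the cardinality of $U_b$. When all variables equal $1$, the
  matrix $M_{\{b\}}$ is a projection of rank $\ell$. Hence it has exactly
  $\ell$ non-zero eigenvalues, which are monomials $\mu_1,\dots,\mu_\ell$.

  Take time modulo $1$, and cut the diagram to the right of $b$ into edges,
  at the crossings and at $\tau=0$. Let $Q$ be the matrix of the walk from
  edge to edge, where passing through $\tau=0$ has weight $z$. Then
  \begin{equation*}
    \det(I-Q)=\det(I-zM_{\{b\}})=\prod_{j=1}^\ell(1-z\mu_j).
  \end{equation*}
  View the rows of $I-Q$ as linear forms in variables $X_e$ indexed by the
  edges. The last edge $e$ of an arc gives the form $X_e$. A point of a
  strand $a$ at $\tau=0$ gives the first form below, and a crossing of $a$
  under $c$ gives the other two, with $\varepsilon=1$:
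  \begin{gather*}
    X_{a,\mathrm{in}}-z^{\varepsilon}X_{a,\mathrm{out}},\qquad
    X_{c,\mathrm{in}}-X_{c,\mathrm{out}},\\
    X_{a,\mathrm{in}}-t_c^{\varepsilon}X_{a,\mathrm{out}}-(1-t_c^{\varepsilon})X_{c,\mathrm{out}}.
  \end{gather*}
  Now reverse the orientation of the strands of $U_b$. Define $I-Q'$ by the
  same forms for the new orientation, with $\varepsilon=-1$ when
  $a\in U_b$ and $\varepsilon=1$ otherwise. The new rows come from the old
  ones by a permutation, by multiplications by $-1$, $-z^{-1}$ or
  $-t_c^{-1}$, and by adding multiples of the second form to the third. The
  factor $-z^{-1}$ occurs $\ell$ times. So, for some monomial $\mu$ in the
  variables $t_c$,
  \begin{equation*}
    \det(I-Q')=\mu\prod_{j=1}^\ell(1-z^{-1}\mu_j^{-1}).
  \end{equation*}
  The sign is checked at $t=1$, where the left side is $(1-z^{-1})^\ell$.

  Put $t_c=e^{s_c}$. For $s=0$ and $\abs{z}=2$ we have $R(Q')<1$. Hence,
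  uniformly for small complex $s$ and $\abs{z}=2$,
  \begin{equation}\label{Loops}
    \sum_{p\geq1}\frac{\tr(Q')^p}{p}=-\log\mu-\sum_{j=1}^\ell\log(1-z^{-1}\mu_j^{-1}).
  \end{equation}
  The left side is a sum over closed paths of the reoriented diagram. Call
  the exponent of $z$ the \emph{degree} of a path. Choose $s_c>0$ for
  $c\in U_b$, and $s_c<0$ otherwise. The only steps of negative weight are
  then the jumps between $U_b$ and its complement. A closed path makes an
  even number of these, so its weight is a positive number times a power of
  $z$. By~\eqref{Loops}, no closed path has positive degree.

  A closed path without jumps runs around a strand of $U_b$ and has
  negative degree. Any other closed path has at least two jumps. So the
  coefficient of $z^0$ on the left of~\eqref{Loops} vanishes to second
  order at $s=0$. It equals $-\log\mu$, which is linear in $s$, and hence
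  it is zero. Thus every closed path has degree at most $-1$.

  Let $\delta$ be the inverse of the number of edges. Let $y(e)$ be the
  supremum of $\text{degree}+\delta\cdot\text{length}$ over paths ending at
  $e$. It is finite, since removing a simple cycle does not decrease this
  quantity. Give the height $y(e)-j$ to the midpoint of the copy of $e$ in
  the time interval $[j,j+1]$. Each step of the reoriented walk, including
  each jump, raises the height by at least $\delta$. At a crossing, give
  the lower strand the height of its incoming edge plus $\delta/3$, and the
  upper strand the height of its outgoing edge minus $\delta/3$. Monotone
  interpolation, and extension to the ends of the arcs, gives the required
  function.
\end{proof}

Let $a\in U_b$. The crossings of a $b$-arc with $a$ are alternately under
and over, starting under, while the difference of heights increases.
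Therefore:
\begin{itemize}
  \item[$(*)$] A $b$-arc crosses $a$ twice or not at all. In the first case
        it has the same height as $a$ exactly once. This happens between
        the two crossings, when the arc is to the right of $a$. The arc is
        lower than $a$ before that time, and higher afterwards.
\end{itemize}
Exchanging left and right gives a diagram of $\Delta^{-1}\alpha\Delta$,
which satisfies the same assumptions. So every statement about which
strands cross, and how often, has a symmetric version.

\begin{lem}\label{Both}
  If $a\in U_b$ and a strand $c$ crosses both $a$ and $b$, then every
  $b$-arc of $c$ crosses $a$.
\end{lem}

\begin{proof}
  By $(*)$, in one period $c$ crosses $a$ at most as often as it crosses
  $b$, with equality only if all its $b$-arcs cross $a$. The reverse
  inequality holds by symmetry.
\end{proof}

\subsection{Construction of a reducing curve}

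Extend the heights of Lemma~\ref{Height} to the whole diagram, respecting
the crossings and the translation rule. Position and height then describe a
motion of $n$ points in the plane. Up to a uniform vertical drift it is
periodic, and it represents $\alpha$.

Suppose that a compact tree $\Gamma(\tau)$ contains a fixed set of at least
$2$ and at most $n-1$ of these points, and avoids the others. Suppose also
that it varies continuously in the Hausdorff metric, with the same
periodicity as the points. The isotopy class of the boundary of a small
regular neighborhood of $\Gamma(\tau)$ is then locally constant in $\tau$.
It gives an essential curve preserved by $\alpha$. So no such tree can
exist.

\begin{lem}\label{NoCross}
  No two strands of $U_b$ cross each other.
\end{lem}

\begin{proof}
  Join two strands of $U_b$ if they cross, and suppose that this graph has
  a component $S$ with at least two elements. Let $W$ be the set of strands
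  which are always to the left of all of $S$; it contains $b$. A strand
  outside $S\cup W$ either is always to the right of all of $S$, or crosses
  a strand of $S$.

  Let $c\notin S$ cross a strand of $S$. Then $c\notin U_b$, so $c$ crosses
  $b$. Call \emph{$W$-arcs} the maximal portions of $c$ which lie to the
  right of all of $W$. In one period, let $\nu$ be the number of $W$-arcs
  which cross some strand of $S$, and $\nu_a\leq\nu$ the number which cross
  a given $a\in S$. We claim that $\nu_a=\nu$.

  In $M_W$, put $t_a=v$ for $a\in S$, put $t_c=w$, and set the remaining
  variables equal to $1$. The paths on $S\cup\{c\}$ form a diagonal block.
  Let $r(v,w)$ be its spectral radius. For $0<v,w<1$ all strands of $S$
  communicate, and every closed path meets $S$. By the Perron--Frobenius
  theorem, $r$ is a simple eigenvalue, so it is analytic. It is therefore a
  single monomial on the open square, and by continuity on $[0,1]^2$. When
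  $w=1$ a particle on $S$ never leaves $S$, so $r(v,1)=1$. Thus
  $r(v,w)=w^e$ for some $e$. By $(*)$, $c$ passes over $a$ exactly $\nu_a$
  times in a period. The path which follows $a$ gives
  $r(1,w)\geq w^{\nu_a}$, and so $e\leq\nu_a$.

  Now let $v=0$. Along a path of positive weight, the number $j$ of strands
  of $S$ strictly to the left of the particle never increases. So it is
  constant on a closed path. It is not the cardinality of $S$, for then
  the particle would stay on $c$, to the right of $S$, forever. If $j>0$,
  the $j$-th and $(j+1)$-th strands of $S$ from the left cross at some
  time, because $S$ is connected. Just before this the particle must be on
  the $(j+1)$-th, and then $j$ drops. Hence $j=0$.

  Consider the last crossing of a $W$-arc with $S$. There $c$ passes over
  the leftmost strand of $S$, which carries the particle since $j=0$. If
  the particle jumped to $c$, it could not leave $c$ before reaching $W$.
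  So it must stay, which has probability $w$. This happens $\nu$ times in
  each period. The trace of the $p$-th power of the block is thus at most
  $nw^{\nu p}$, so $r(0,w)\leq w^\nu$ and $e\geq\nu$. The claim is proved.

  By the claim, $c$ crosses every strand of $S$. By Lemma~\ref{Both} and
  $(*)$, each $b$-arc of $c$ crosses each strand of $S$ exactly twice. By
  the claim again, all these crossings lie in a single $W$-arc. Let
  $I(\tau)$ be the smallest interval containing the heights of $S$ at time
  $\tau$. By $(*)$, the height of a $b$-arc of $c$ can lie in $I(\tau)$ only
  between its first and last crossings with $S$. At such times $c$ is
  strictly to the right of all of $W$.

  Let $\xi(\tau)$ be the position of the rightmost strand of $W$. For small
  $\epsilon>0$, let $\Gamma(\tau)$ be the vertical segment
  $\{\xi(\tau)+\epsilon\}\times I(\tau)$, together with the horizontal
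  segments joining it to the points of $S$. This tree avoids $W$ and the
  strands to the right of $S$. A strand $c$ as above avoids the vertical
  segment, by the previous paragraph and compactness. It avoids the
  horizontal segments by $(*)$. So $\Gamma(\tau)$ contains the points of
  $S$ and no others, which is impossible.
\end{proof}

We can now finish the proof of Theorem~\ref{Second}. Choose $b$ and
$a\in U_b$ so that no strand stays between them at all times. A strand
which is sometimes between them crosses one of them. By
Lemma~\ref{NoCross} and its symmetric version, it crosses both. By
Lemma~\ref{Both}, every $b$-arc crosses $a$. By $(*)$, each $b$-arc starts
lower than $a$ and ends higher than $a$. It starts under $b$ and ends over
$b$, so in extending the heights we may give $b$ the same height as $a$.

Let $\Gamma(\tau)$ be the horizontal segment from $b$ to $a$. A third point
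on it would belong to a $b$-arc and have the height of $a$, without being
to the right of $a$. This is excluded by $(*)$. Since $n\geq3$, the segment
gives a reducing curve, a contradiction. \qed

\subsection{Quantum representations}

We deduce Corollary~\ref{AMUzero} by the specialization argument
of~\cite{AMU,EJ}.

\begin{proof}[Proof of Corollary~\ref{AMUzero}]
  The surface is some $D_n$. Boundary twists act by scalars, so we may
  regard $g$ as a pure braid $\alpha$. Giving a hole the color $0$ deletes
  its strand, so we may assume that $\alpha$ is pseudo-Anosov.

  Color the holes by even integers $N_i\geq2$, and the outer circle by
  $\sum N_i-2l$, where $l=1$ or $2$. For large $r$, the representation
  $\rho_{r,c}$ is the braid action on the highest weight vectors of weight
  $\sum N_i-2l$ in the tensor product of the $U_v(\mathfrak{sl}_2)$-modules
  of highest weights $N_i$, at a primitive $r$-th root of unity $v$.
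  Different primitive roots give Galois conjugate matrices. Up to a scalar
  of modulus $1$ and the change $v\mapsto v^{-1}$, the eigenvalues are
  known. For $l=1$ they are those of the Gassner matrix at $t_i=v^{2N_i}$,
  with one eigenvalue $1$ removed~\cite[\S2]{Mar}. For $l=2$ and all
  $N_i=N$ they are those of $K_\alpha(v^{2N},v^{-2})$~\cite{JK}.

  By Theorem~\ref{Second}, one of the two matrices has spectral radius
  greater than $1$ on a non-empty open subset of its unit torus. For a
  large even $N$, the corresponding curve
  \begin{equation*}
    v\mapsto(v^{2N},v^{2N^2},\dots,v^{2N^n})
    \qquad\text{or}\qquad v\mapsto(v^{2N},v^{-2}),\qquad\abs{v}=1,
  \end{equation*}
  meets this subset. Fix the colors accordingly. The spectral radius then
  exceeds $1$ on an open arc of values of $v$, while the determinant has
  modulus $1$. For every large $r$ this arc contains a primitive $r$-th
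  root of unity. At such a root, no positive power of the matrix is scalar.
\end{proof}

\section{Examples}

\subsection{\texorpdfstring{Example 1: $\alpha=\sigma_1\sigma_2^{-1}\sigma_3^{-1}\in B_4$}{Example 1}}

Here $\GR(\alpha)$ is the largest root $\lambda\approx2.2966$ of
$X^4-2X^3-2X+1$, and Kolev~\cite{Kol} proves that~\eqref{Kolev} is strict.
The foliations have one prong at each puncture and at $\infty$, and one
interior singularity with three prongs. (The only other possibility on a
sphere with five marked points would make $\lambda$ quadratic.)
By~\cite{McM13}, finite covers of the punctured disk do not close the gap.
In our notation $k=5$, and the signs~\eqref{Signs} give integer matrices
with $R(B^{(m)}_\alpha(t))^{1/m}\to\lambda$.

\subsection{\texorpdfstring{Example 2: $\alpha=\sigma_1^2\sigma_2^4\in P_3$}{Example 2}}

The strands $1$ and $3$ never cross. For $b=1$, the $b$-arc of strand $2$
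crosses strand $3$ four times, so $(*)$ fails. Accordingly the non-zero
eigenvalue of $M_{\{1\}}$,
\begin{equation*}
  t_2^2\bigl(1-(1-t_2^{-1})(1-t_3)\bigr),
\end{equation*}
is not a monomial. The product $(1-t_2^{-1})(1-t_3)$ is the weight of a
closed path of degree $0$ in the reoriented diagram.

\begin{rem}
  Two questions remain open. We do not know whether~\eqref{Lower} holds
  without the condition $m\geq\GR(\alpha)^C$. This would give a single $m$
  which computes the entropy of all braids in $B_n$ within a prescribed
  relative error. Nor do we know whether the two-variable matrix
  $K_\alpha$ alone suffices in Theorem~\ref{Second}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AMU} J.~E. Andersen, G.~Masbaum and K.~Ueno, \emph{Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$}, Math. Proc. Cambridge Philos. Soc. \textbf{141} (2006).

\bibitem{BB} G.~Band and P.~Boyland, \emph{The Burau estimate for the entropy of a braid}, Algebr. Geom. Topol. \textbf{7} (2007).

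\bibitem{BH} M.~Bestvina and M.~Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. \textbf{135} (1992).

\bibitem{Big99} S.~Bigelow, \emph{The Burau representation is not faithful for $n=5$}, Geom. Topol. \textbf{3} (1999).

\bibitem{Big01} S.~Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{Bir} J.~S. Birman, \emph{Braids, links, and mapping class groups}, Ann. of Math. Studies \textbf{82}, 1974.

\bibitem{BGG} J.~S. Birman, V.~Gebhardt and J.~Gonz\'alez-Meneses, \emph{Conjugacy in Garside groups I: cyclings, powers, and rigidity}, Groups Geom. Dyn. \textbf{1} (2007).

\bibitem{Bow} R.~Bowen, \emph{Entropy and the fundamental group}, Lecture Notes in Math. \textbf{668}, 1978.

\bibitem{Boy} D.~W. Boyd, \emph{Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory \textbf{13} (1981).

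\bibitem{CS} D.~C. Cohen and A.~I. Suciu, \emph{Homology of iterated semidirect products of free groups}, J. Pure Appl. Algebra \textbf{126} (1998).

\bibitem{Det} R.~Detcherry, \emph{The Andersen--Masbaum--Ueno conjecture for the derived subgroup of the Johnson kernel}, arXiv:2603.29397.

\bibitem{EJ} J.~K. Egsgaard and S.~F. J{\o}rgensen, \emph{The homological content of the Jones representations at $q=-1$}, arXiv:1402.6059.

\bibitem{FH} E.~Fadell and S.~Husseini, \emph{The Nielsen number on surfaces}, Contemp. Math. \textbf{21}, 1983.

\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67}, 1979.

\bibitem{Fri} D.~Fried, \emph{Entropy and twisted cohomology}, Topology \textbf{25} (1986).

\bibitem{Had} A.~Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. \textbf{24} (2020).

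\bibitem{JK} C.~Jackson and T.~Kerler, \emph{The Lawrence--Krammer--Bigelow representations of the braid groups via $U_q(\mathfrak{sl}_2)$}, Adv. Math. \textbf{228} (2011).

\bibitem{Jia} B.~Jiang, \emph{Estimation of the number of periodic orbits}, Pacific J. Math. \textbf{172} (1996).

\bibitem{JG} B.~Jiang and J.~Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. \textbf{160} (1993).

\bibitem{JZ} B.~Jiang and H.~Zheng, \emph{A trace formula for the forcing relation of braids}, Topology \textbf{47} (2008).

\bibitem{Jon} V.~F.~R. Jones, \emph{Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. \textbf{126} (1987).

\bibitem{Kaw} Y.~Kawashima, \emph{A new relationship between the dilatation of pseudo-Anosov braids and fixed point theory}, arXiv:1801.04790.

\bibitem{Kob} T.~Koberda, \emph{Asymptotic linearity of the mapping class group and a homological version of the Nielsen--Thurston classification}, Geom. Dedicata \textbf{156} (2012).

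\bibitem{Kol} B.~Kolev, \emph{Entropie topologique et repr\'esentation de Burau}, C. R. Acad. Sci. Paris S\'er. I \textbf{309} (1989). English version: \emph{Topological entropy and Burau representation}, arXiv, 2003.

\bibitem{Kra} D.~Krammer, \emph{Braid groups are linear}, Ann. of Math. \textbf{155} (2002).

\bibitem{Law} R.~J. Lawrence, \emph{Homological representations of the Hecke algebra}, Comm. Math. Phys. \textbf{135} (1990).

\bibitem{Liu} Y.~Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem{Lon} D.~D. Long, \emph{Constructing representations of braid groups}, Comm. Anal. Geom. \textbf{2} (1994).

\bibitem{Mar} J.~Martel, \emph{Colored version for Lawrence representations}, arXiv:2004.00977.

\bibitem{McM03} C.~T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003).

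\bibitem{McM13} C.~T. McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. \textbf{88} (2013).

\bibitem{Par} S.~Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, preprint, 2021.

\bibitem{San} R.~Santharoubane, \emph{Action of $M(0,2n)$ on some kernel spaces coming from $\mathrm{SU}(2)$-TQFT}, J. London Math. Soc. \textbf{95} (2017).

\end{thebibliography}

\end{document}
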